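# You Can Beat Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the solutions of a binary constraint satisfaction problem with $m$ constraints and domain size $q$ in time $(q+\log m)^{O(m\sqrt{\log\log m/\log m})}$, up to a polynomial factor. The algorithm is deterministic and uses polynomial space. On cubic expanders the exponent is $o(\mathrm{tw})$, so Marx's question "Can you beat treewidth?" has a positive answer. It follows that $k$-paths, $k$-cycles, $k$-matchings and all other $k$-edge subgraphs can be counted in time $k^{O(k)}n^{o(k)}$. The same method computes permanents with $n^{1+o(1)}$ nonzero entries in time $2^{o(n)}$. In the other direction, we prove the feedback vertex set lower bounds asked for by Lampis and Vasilakis, under assumptions that survive the recent refutation of ETH.

## 1. Introduction

Lampis and Vasilakis [1] ask whether one can beat the obvious dynamic program on a tree decomposition when it stores a large number for each vertex of a bag, and so takes time $n^{O(\mathrm{tw})}$. For Bounded Degree Vertex Deletion and Defective Coloring they answer no, assuming the Exponential Time Hypothesis (ETH) and its strong form.

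The general form of this question is due to Marx [2]. Let $H$ be a graph with a $q\times q$ integer matrix $M_e$ on each edge, and put

$$Z(H,M)=\sum_{\phi:V(H)\to[q]}\ \prod_{e=vw\in E(H)}M_e(\phi(v),\phi(w)).$$

Special cases count the solutions of a binary constraint satisfaction problem (CSP), the homomorphisms from $H$ to a $q$-vertex graph, and the colorful copies of $H$ in such a graph. Dynamic programming uses tables of size $q^{\mathrm{tw}(H)+1}$. Is there a class of graphs of unbounded treewidth on which the exponent can be $o(\mathrm{tw}(H))$?

### Previous results

**Lower bounds.** Under ETH, Marx [2] excluded the exponent $o(\mathrm{tw}/\log\mathrm{tw})$ and conjectured that the logarithm can be removed. Curticapean, Döring, Neuen and Wang [3] state this as the "You Cannot Beat Treewidth" conjecture: under ETH, there is an $\alpha>0$ such that no fixed $H$ admits an $O(n^{\alpha\,\mathrm{tw}(H)})$ algorithm for detecting colorful copies.

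**Upper bounds.** For general patterns with $m$ edges, the known exponents are linear in $m$. Curticapean, Dell and Marx [4] count subgraphs in time $m^{O(m)}n^{0.174m+o(m)}$. The recent bounds in [5] also have linear exponents.

**The refutation of ETH.** In October 2026, OpenAI [6] and Claude (Anthropic) [7] announced subexponential algorithms for counting satisfying assignments. For fixed clause width, the running times are $2^{O(n\log\log n/\sqrt{\log n})}$ in the number of variables and $2^{O(s/\sqrt{\log s})}$ in the formula size $s$; see [8, 9].

This makes the conjecture above vacuous as stated, but the two time bounds do not decide its conclusion. Encoding an arbitrary $q\times q$ table takes $q^{\Omega(1)}$ clauses of width about $2\log q$, so neither bound gives a running time polynomial in $q$ for fixed $H$. Indeed, [5] lists problems with running time $n^{ck}$ in a pattern size $k$ among those for which no suitable reduction to the new algorithms is known.

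### New results

Logarithms are binary, and $L$ denotes the input length. For $m\ge4$ put

$$\varepsilon(m)=\sqrt{\log\log m/\log m}.$$

The function $m\varepsilon(m)$ is increasing and is $o(m)$. All algorithms below are deterministic, and their proofs use no complexity assumption.

**Theorem 1.** If $H$ has at most $m$ edges, then $Z(H,M)$ can be computed in time $(q+\log m)^{O(m\varepsilon(m))}L^{O(1)}$ and space $L^{O(1)}$.

**Corollary 2.**

(a) Fix a family of cubic expanders and any $\alpha>0$. For every sufficiently large $H$ in the family, the colorful copies of $H$ in an $n$-vertex graph can be counted in time $O(n^{\alpha\,\mathrm{tw}(H)})$. Thus the conclusion of the conjecture is false.

(b) If $H$ has $m$ edges and no isolated vertex, its copies in an $n$-vertex graph can be counted in time $m^{O(m)}n^{O(m\varepsilon(m))}$.

(c) If the constraints of a CSP are given as lists of tuples and their arities sum to $m$, its solutions can be counted in time $L^{O(m\varepsilon(m))}$.

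(d) Theorem 1 remains true if $m$ bounds only the feedback edge number of $H$.

For some problems the method tolerates polynomial density. With one Boolean variable per nonzero entry, the size bound of [6, 7] is subexponential for an $n\times n$ zero-one permanent only when there are $o(n\sqrt{\log n})$ nonzero entries. We can handle $n^{1+o(1)}$.

**Theorem 3.** Let $\log\log n/\log n\le\gamma\le1/2$. The permanent of an $n\times n$ integer matrix with at most $n^{1+\gamma}$ nonzero entries can be computed in time $2^{O(n\sqrt\gamma\log(1/\gamma))}L^{O(1)}$ and space $L^{O(1)}$.

Finally we return to the problems of [1]. Given a graph and an integer $\Delta$, Bounded Degree Vertex Deletion asks for the fewest vertex deletions that leave maximum degree at most $\Delta$. Defective Coloring asks for a coloring in which every vertex has at most $\Delta$ neighbors of its own color.

The open question of [1] is whether time $n^{o(\mathrm{fvs})}$ can be excluded for the first problem, and for the second with two colors. Here $\mathrm{fvs}$ is the feedback vertex set number. The earlier reductions [10, 11] increase the parameter at least quadratically. We give a linear reduction, which also bounds the tree-depth $\mathrm{td}$.

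**Theorem 4.** Suppose that Bounded Degree Vertex Deletion, or Defective Coloring with two colors, can be solved in time $f(p)n^{o(p)}$, where $p=\mathrm{fvs}+\mathrm{td}$. Then:

1. $k$-Clique can be solved in time $f'(k)n^{o(k)}$ for some function $f'$.
2. For every $\eta>0$, CNF-SAT with $n$ variables and $M$ clauses of unbounded width can be solved in time $2^{\eta n}M^{O_\eta(1)}$.

Neither consequence is known. For unbounded width, even time $2^{(1-\eta)n}M^{O(1)}$ remains open after the refutation of ETH [8].

### Method and credit

We place the variables and constraints on the vertices of a $d$-dimensional cube. After we guess a few linear forms, each constraint can recover its variables from variables at distance about $\sqrt d$. Each monomial of the resulting product then crosses *some* coordinate cut only rarely. We evaluate different monomials using different cuts, so no single small separator is needed.

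Interpolating parity on the middle layers of the cube is an idea of Alman and Williams [12]. Assigning each monomial to a group of variables in which it has low degree follows Croot, Lev and Pach [13]. Hrubeš's sum-of-squares formulas [14] suggested splitting one tensor among several cuts. The two-phase routing follows Valiant and Brebner [15].

We know the proofs of [6, 7] only through descriptions in later papers such as [9, 16]. These mention a recursion on grids and a decomposition of the identity matrix, and they prompted our approach. Sections 3 and 4 may therefore overlap with those proofs, and we claim no priority for the sparse Boolean case, where their bound is better than ours. We use no result from [6, 7]. To our knowledge, the four statements above are new.

## 2. A summation theorem

The *sites* are the $K=2^d$ elements of $Q=\{0,1\}^d$, with Hamming distance and addition $\oplus$. A *system* consists of:

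- a finite set $X$ of variables, each owned by one site, where $x_u$ denotes the variables owned by $u$;
- for each site $u$, a weight function $w_u(x_u)$, defined on zero-one inputs;
- for each site $u$, a polynomial $F_u(x)$, which may involve the variables of any site.

Its *value* is

$$Z=\sum_{x\in\{0,1\}^X}\ \prod_{u\in Q}w_u(x_u)F_u(x).$$

Polynomials are formal: we never reduce them by $\xi^2=\xi$. Degree means total degree.

A *read* is a pair $(\xi,v)$ such that the variable $\xi$ occurs in $F_v$. Its *source* is the owner of $\xi$, and its *target* is $v$. A system has *range* $R$ if the source and target of every read are at distance at most $R$.

**Theorem 5.** Let $d\ge2$, and let $A,D,P$ be positive integers with

$$A\le d\le D,\qquad P\ge K,\qquad \delta:=\sqrt{(\log D)/d}\le1/2 .$$

Consider a system in which every site $u$ satisfies the following:

1. It owns at most $AP$ variables.
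2. The degree of $F_u$ is at most $P$.
3. It is the source of at most $DP$ reads and the target of at most $DP$ reads.

Suppose that the weights are integers computed by given Boolean circuits, and that each $F_u$ is given as a product of explicitly listed integer polynomials. Then $Z$ can be computed in time

$$2^{O(KP\,\delta\log(A/\delta))}\,(L+KDP)^{O(1)}$$

and space $(L+KDP)^{O(1)}$.

All implied constants are absolute. In Sections 3 and 4, polynomial time, space and bit length are measured in $L+KDP$.

## 3. Shortening the reads

For $y:Q\to\mathbb Q$, write $\hat y(\sigma)=\sum_{u\in Q}(-1)^{\sigma\cdot u}y(u)$. The first lemma writes any translation of the cube as a short-range operator plus an operator of low rank.

**Lemma 6.** Let $s\in Q$ and let $r\ge1$ be an integer. There are a set $\mathcal B\subseteq Q$ with $|\mathcal B|\le2e^{-r^2/(2d)}K$ and rationals $c_a,c'_\sigma$ such that, for all $y$ and all $v\in Q$,

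$$y(v\oplus s)=\sum_{a\in Q,\ |a|\le r}c_a\,y(v\oplus a)+\sum_{\sigma\in\mathcal B}c'_\sigma(-1)^{\sigma\cdot v}\,\hat y(\sigma).\tag{1}$$

They can be computed in time polynomial in $K$ and $r$.

*Proof.* Put

$$j(\sigma)=\sum_{i:\,s_i=1}\sigma_i=\sum_{i:\,s_i=1}\frac{1-(-1)^{\sigma_i}}2 .$$

The interval $J=[\,|s|/2-r/2,\ |s|/2+r/2\,]$ contains at most $r+1$ integers. Interpolate a polynomial $\pi$ of degree at most $r$ with $\pi(j)=(-1)^j$ at these integers. Expanding in the quantities $(-1)^{\sigma_i}$, whose squares are 1, gives

$$\pi(j(\sigma))=\sum_{|a|\le r}c_a(-1)^{\sigma\cdot a}.$$

Let $\mathcal B=\{\sigma:j(\sigma)\notin J\}$. For uniform $\sigma$, the number $j(\sigma)$ is a sum of at most $d$ fair bits. Hoeffding's inequality gives the bound on $|\mathcal B|$.

Put $c'_\sigma=K^{-1}\big((-1)^{\sigma\cdot s}-\pi(j(\sigma))\big)$, which is zero outside $\mathcal B$. Identity (1) follows by applying the inversion formula

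$$y(v\oplus a)=K^{-1}\sum_\sigma(-1)^{\sigma\cdot v}(-1)^{\sigma\cdot a}\hat y(\sigma)$$

to the left side and to the first sum on the right. ∎

From now on fix

$$r=\lceil\sqrt{6d\ln D}\,\rceil,\qquad R=2r .$$

Then $e^{-r^2/(2d)}\le D^{-3}$ and $R=O(\delta d)$.

**Lemma 7.** For a system as in Theorem 5, one can compute in polynomial time linear forms $\ell=(\ell_1,\dots,\ell_\rho)$, with $\rho\le12KP/d^2$, and for each read $(\xi,v)$ an identity

$$\xi=\lambda_{\xi,v}(x)+\mu_{\xi,v}(\ell(x)).\tag{2}$$

Here $\lambda_{\xi,v}$ and $\mu_{\xi,v}$ are rational linear forms, and $\lambda_{\xi,v}$ involves only variables owned within distance $R$ of $v$. Each $\ell_j$ is a signed sum of at most $K$ variables, with repetitions allowed.

*Proof.* Greedily color the reads with $2DP$ colors so that reads with a common source or a common target have different colors. Distribute the colors among the sites, giving each site at most $b=\lceil2DP/K\rceil\le3DP/K$ colors. The *relay* of a read is the site that holds its color.

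At most $b$ reads have a given source and relay. Number them within each such pair. Likewise, at most $b$ reads have a given relay and target, and we number these separately.

*First phase.* For each $s\in Q$ and $j\in[b]$, define a vector $y$ of variables as follows. The entry $y(u)$ is the variable of the $j$-th read with source $u$ and relay $u\oplus s$, or 0 if there is no such read. Apply (1) with $v$ equal to the relay. This expresses the variable of each read in terms of variables owned within distance $r$ of its relay, and of the forms $\hat y(\sigma)$ with $\sigma\in\mathcal B$.

*Second phase.* For each $s$ and $j$, now let $y(u)$ be the variable of the $j$-th read with relay $u$ and target $u\oplus s$, or 0. Apply (1) with $v$ equal to the target. This expresses the variable of each read in terms of variables of reads whose relays lie within distance $r$ of its target, and of further forms $\hat y(\sigma)$.

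Substituting the first-phase identities into the second-phase identities gives (2), where $\ell$ lists all the forms $\hat y(\sigma)$ used. There are $2Kb$ vectors $y$, and each contributes at most $2K/D^3$ forms. Hence

$$\rho\le4K^2b/D^3\le12KP/D^2\le12KP/d^2 .\qquad∎$$

**Lemma 8.** The value $Z$ is a rational linear combination of the values of $2^{O(KP/d)}$ systems of range $R$. These systems have the original variables and owners, and their polynomials have degree at most $P$. Each system and its coefficient can be produced in polynomial time.

*Proof.* On zero-one inputs, $\ell(x)$ lies in $\{-K,\dots,K\}^\rho$. For $h$ in this set, obtain $F_v^h$ from $F_v$ by simultaneously replacing each variable $\xi$ with $\lambda_{\xi,v}(x)+\mu_{\xi,v}(h)$. The substitution is affine, so it does not increase the degree. By (2),

$$Z=\sum_h\sum_x\ \mathbf 1[\ell(x)=h]\ \prod_u w_u(x_u)F_u^h(x).$$

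Inverting a Vandermonde matrix gives rationals $\kappa_{a,\theta}$ such that

$$\mathbf 1[t=a]=\sum_{\theta=1}^{2K+1}\kappa_{a,\theta}\,\theta^{\,t}\qquad\text{for all }a,t\in\{-K,\dots,K\}.$$

Expand each indicator $\mathbf 1[\ell_j(x)=h_j]$ in this way. The function $\prod_j\theta_j^{\ell_j(x)}$ is a product of functions of single variables, so it can be absorbed into the weights. There are $(2K+1)^{2\rho}=2^{O(KP/d)}$ choices of $h$ and $(\theta_1,\dots,\theta_\rho)$. ∎

## 4. Summing a system of short range

We need two interpolation formulas. Fix $E$, and let $\Lambda_{j,t}$ be the coefficient of $T^j$ in the Lagrange basis polynomial of the node $t\in\{0,\dots,E\}$. Then

$$[T^j]\,g=\sum_{t=0}^E\Lambda_{j,t}\,g(t)\qquad\text{whenever }\deg g\le E.\tag{3}$$

For a multivariate polynomial $G(y)$ of degree at most $E$ and a multi-index $\beta$ with $|\beta|\le E$,

$$[y^\beta]\,G=\frac1{\beta!}\sum_{0\le\nu\le\beta}(-1)^{|\beta|-|\nu|}\binom\beta\nu\sum_{t=0}^E\Lambda_{|\beta|,t}\,G(t\nu).\tag{4}$$

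To check (4), note that by (3) the inner sum is the value at $\nu$ of the homogeneous part of $G$ of degree $|\beta|$. The outer sum is a finite difference of order $\beta$. It sends $y^\beta$ to $\beta!$. It annihilates every other monomial of the same degree, because such a monomial has some exponent smaller than the corresponding entry of $\beta$. Formula (4) has at most $2^{|\beta|}(E+1)$ terms, and its coefficients do not depend on $G$.

**Lemma 9.** Consider a system of range $R$ on a cube of dimension $c\ge1$, with at most $AP$ variables per site and polynomials of degree at most $P$. Put

$$E=2^cP,\qquad B=\min\{E,\lfloor ER/c\rfloor\}.$$

Its value is a rational linear combination of at most

$$(E+1)^{2c+1}\,2^B\binom{AE+B}{B}\tag{5}$$

products $Z'Z''$. Here $Z'$ and $Z''$ are values of systems on cubes of dimension $c-1$ that satisfy the same three bounds.

*Proof.* **Choosing a cut for each monomial.** Introduce indeterminates $z_1,\dots,z_c$, and write $z^a=\prod_{i:\,a_i=1}z_i$ for $a\in\{0,1\}^c$. Obtain $F_u^z$ from $F_u$ by multiplying every variable owned by $v$ by $z^{u\oplus v}$, for each site $v$. Put

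$$Z(z)=\sum_x\prod_uw_u(x_u)F_u^z(x).$$

The value of the system is $Z(1,\dots,1)$, which is the sum of the coefficients of $Z(z)$.

A monomial of $\prod_uF_u$ has at most $E$ variable occurrences. Each occurrence receives at most $R$ factors $z_i$, all distinct. Hence $Z(z)$ has degree at most $E$ in each $z_i$ and total degree at most $ER$. Every monomial $z^\alpha$ of $Z(z)$ therefore has an index $i$ with $\alpha_i\le B$. Let $i(\alpha)$ be the first such index.

Let $Z_i(z)$ be the sum of the terms of $Z(z)$ whose degree in $z_i$ is at most $B$. The coefficient of $z^\alpha$ is the same in $Z$ and in $Z_{i(\alpha)}$. Applying (3) in each coordinate gives

$$Z(1,\dots,1)=\sum_{\substack{\alpha\in\{0,\dots,E\}^c\\ \min_i\alpha_i\le B}}\ \sum_{z\in\{0,\dots,E\}^c}\Big(\prod_{j=1}^c\Lambda_{\alpha_j,z_j}\Big)Z_{i(\alpha)}(z).\tag{6}$$

**Splitting along the cut.** Fix $i$. Coordinate $i$ divides the cube into halves $C_0$ and $C_1$, which own the variables $x^0$ and $x^1$. Let $z'$ be $z$ with $z_i$ replaced by 1. Take a second copy $y=(y^0,y^1)$ of the variables and define

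$$G(x;y)=\prod_{u\in C_0}F_u^{z'}(x^0,y^1)\ \prod_{u\in C_1}F_u^{z'}(y^0,x^1).$$

The copy $y$ is used exactly for the reads that cross the cut, and these are exactly the reads that receive a factor $z_i$. Thus $\prod_uF_u^z(x)=G(x;z_ix)$, while $G$ itself does not depend on $z_i$. It follows that

$$Z_i(z)=\sum_{|\beta|\le B}z_i^{|\beta|}\sum_x\Big(\prod_uw_u(x_u)\Big)\,x^\beta\ [y^\beta]G(x;y).\tag{7}$$

There are at most $AE$ variables, so there are at most $\binom{AE+B}B$ choices of $\beta=(\beta^0,\beta^1)$.

Now fix an integer point $z$ from (6). The degree of $G$ in $y$ is at most $E$. By (4), we may replace $[y^\beta]G(x;y)$ with a combination of at most $2^B(E+1)$ values $G(x;\eta)$. The integer points $\eta=(\eta^0,\eta^1)$ and the coefficients are independent of $x$. For fixed $\beta$ and $\eta$, the sum over $x$ factors as

$$\Big(\sum_{x^0}(x^0)^{\beta^0}\prod_{u\in C_0}w_u(x_u)F_u^{z'}(x^0,\eta^1)\Big)\Big(\sum_{x^1}(x^1)^{\beta^1}\prod_{u\in C_1}w_u(x_u)F_u^{z'}(\eta^0,x^1)\Big).$$

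Absorb the two monomials into the weights. Each factor is then the value of a system on one half of the cube. Its polynomials arise by scaling variables and by substituting constants, so neither the degree nor the range increases. Multiplying the numbers of terms in (6), (7) and (4) gives (5). ∎

**Proof of Theorem 5.** Apply Lemma 8. To each resulting system apply Lemma 9 recursively, until the dimension is $\lceil d/2\rceil$. Then sum over all assignments directly.

*Number of calls.* At every splitting step $c\ge d/2$, so $B=O(\delta E)$. Since also $B\le E$, we have

$$\log\Big(2^B\binom{AE+B}B\Big)\le B\log\frac{4eAE}B=O\big(E\,\delta\log(A/\delta)\big).$$

The values $E=2^cP$ sum to at most $2KP$ over the levels. These factors therefore multiply to $2^{O(KP\delta\log(A/\delta))}$.

The factors $(E+1)^{2c+1}$, together with the two calls per product, contribute $2^{O(d^2\log(KP))}$ over all levels. This is $2^{O(KP/d)}$, because $d\le\log(KP)$.

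A system at the bottom has at most $2\sqrt K\,AP=O(KP/d)$ variables, so it has $2^{O(KP/d)}$ assignments. Lemma 8 contributes another factor $2^{O(KP/d)}$. Since $1/d\le\delta$, all these factors fit within the stated bound.

*Bit length and space.* In a system from Lemma 8, clear denominators by multiplying each weight and each polynomial by an integer of polynomial bit length, and divide the result at the end. A recursive call is then described by a monomial factor for each weight and, for each pair of a site and a variable, an integer that scales or replaces that variable. There are at most $d$ levels, and each adds $O(d\log(KP))$ bits to these integers.

All weights and polynomials can therefore be evaluated in polynomial time, without expanding any product. Every call returns an integer of polynomial bit length. The coefficients in Lemma 9 are computable in polynomial time and have common denominator $(E!)^{c+2}$, so the partial sums also have polynomial bit length. Enumerating the terms depth first uses polynomial space. ∎

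## 5. The algorithms

**Proof of Theorem 1.** Remove isolated vertices, each of which contributes a factor $q$. We may assume that $H$ has exactly $m$ edges. We may also assume $m\ge2^{32}$, since otherwise exhaustive search suffices. Pad the matrices with zeros so that $q\ge\log m$. Put

$$d=\lfloor\tfrac12\log m\rfloor,\qquad K=2^d,\qquad g=\lceil m/K\rceil,\qquad p=\lceil\log_dq\rceil .$$

Then $K\le\sqrt m$ and $p\log d\le2\log q$.

Call a vertex *heavy* if its degree exceeds $m/K$, and *light* otherwise. There are at most $2K$ heavy vertices. We sum over their at most $q^{2\sqrt m}$ assignments. Fix one of them.

Identify each $a\in[q]$ with a distinct string $(a_1,\dots,a_p)\in[d]^p$. For each light vertex $v$, introduce variables $x_{v,j,t}$ for $j\in[p]$ and $t\in[d]$, and put $\chi_{v,a}=\prod_{j=1}^px_{v,j,a_j}$. For a heavy vertex $v$, let $\chi_{v,a}$ be 1 if $v$ was assigned $a$ and 0 otherwise. For an edge $e=vw$, put

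$$f_e=\sum_{a,b\in[q]}M_e(a,b)\,\chi_{v,a}\,\chi_{w,b}.$$

This polynomial has degree at most $2p$ and involves at most $2pd$ variables.

Distribute the edges among the sites, at most $g$ per site, and let $F_u$ be the product of the $f_e$ placed at $u$. Place the light vertices one at a time, each at a site whose current degree sum is smallest. Every site ends with degree sum at most $2m/K+m/K\le3g$. A site owns the variables of its vertices. Its weight is 1 if, for each of its vertices $v$ and each $j$, exactly one $x_{v,j,t}$ equals 1. Otherwise its weight is 0.

An assignment of weight 1 selects one string for each light vertex. A string that represents no element of $[q]$ makes an incident $f_e$ vanish. So the value of the system is exactly the contribution of the fixed heavy assignment to $Z(H,M)$.

Take $P=3gp$ and $A=D=d$. Then $P\ge K$, and $\delta=\sqrt{(\log d)/d}\le1/2$ because $d\ge16$. Each site owns at most $3gpd$ variables, and its polynomial has degree at most $2gp$. It is the target of at most $2gpd$ reads. A variable of $v$ is read by at most $\deg v$ sites, so each site is the source of at most $3gpd$ reads. Theorem 5 applies, and

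$$KP\,\delta\log(A/\delta)=O(mp\,\delta\log d)=O(m\,\varepsilon(m)\log q).$$

The factor $q^{2\sqrt m}$ is absorbed in this bound. ∎

**Proof of Corollary 2.**

(a) Let $M_{vw}$ record adjacency between host vertices of color $v$ and host vertices of color $w$. Cubic expanders with $m$ edges have treewidth $\Omega(m)$, and $\varepsilon(m)\to0$.

(b) We may assume $m\le n^2$, since otherwise the answer is zero. By Möbius inversion, the number of injective homomorphisms from $H$ to the host graph $G$ is

$$\sum_\pi\Big(\prod_{S\in\pi}(-1)^{|S|-1}(|S|-1)!\Big)\hom(H/\pi,G),$$

where $\pi$ ranges over the partitions of $V(H)$; see [4]. There are $m^{O(m)}$ partitions. A quotient with a loop contributes zero. Every other quotient has at most $m$ edges, so Theorem 1 applies to it. Finally divide by $|\mathrm{Aut}(H)|$.

(c) Use the incidence graph of the instance, which has at most $m$ edges. A constraint vertex ranges over the tuples of its constraint, and each edge tests that the tuple agrees with a variable. All domains have size at most $L$.

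(d) Allow weights on the values of each vertex. Repeatedly sum out a vertex of degree at most two, and merge parallel edges by entrywise multiplication. This takes polynomial time and does not increase the feedback edge number. If a nonempty graph remains, it has $m'$ edges and at most $2m'/3$ vertices. Its feedback edge number is then at least $m'/3$, so $m'\le3m$. Absorb the vertex weights into edges and apply Theorem 1. ∎

**Proof of Theorem 3.** Assume that $n$ is large. Put $d=\lfloor\frac12\log n\rfloor$, $K=2^d$ and $D=\lceil n^\gamma\rceil$. Then $D\ge d$ and $\delta=\sqrt{(\log D)/d}=\Theta(\sqrt\gamma)$. Ryser's formula for an $n'\times n'$ matrix is

$$\operatorname{per}M=(-1)^{n'}\sum_{x\in\{0,1\}^{n'}}\ \prod_j(-1)^{x_j}\prod_i\Big(\sum_jM_{ij}x_j\Big).$$

If $\delta>1/2$, then $\gamma=\Omega(1)$ and evaluating this formula directly suffices.

Otherwise, expand the permanent along all rows and columns that have more than $nD/K$ nonzero entries. There are at most $2K$ of these. We obtain at most $n^{2K}=2^{O(\sqrt n\log n)}$ smaller matrices with no such row or column.

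In one of these matrices, let the *load* of a column be $D$ plus its number of nonzero entries. The loads sum to at most $2nD$, and each is at most $2nD/K$. Greedy placement gives each site a set of columns of total load at most $4nD/K$, and hence at most $4n/K$ columns. Place the rows in the same way.

A site owns the variables of its columns, and its weight is the product of their signs $(-1)^{x_j}$. Its polynomial is the product of the linear forms of its rows. Theorem 5 applies with $A=1$ and $P=\lceil4n/K\rceil$. The exponent is $O(n\delta\log(1/\delta))$, which also absorbs the factor $n^{2K}$. ∎

## 6. The two bounded degree problems

We now prove Theorem 4. In *Block-SAT* there are variables $x_1,\dots,x_k\in[N]$ and $M\ge1$ nonempty clauses $C\subseteq[k]\times[N]$. A clause $C$ is satisfied if $(i,x_i)\in C$ for some $i$.

We reduce Block-SAT to each of the two problems in time $(kNM)^{O(1)}$. The resulting graph has a set of at most $6k+2$ vertices whose removal leaves a forest of height at most three. Thus $\mathrm{fvs}+\mathrm{td}=O(k)$.

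This implies the theorem. For Clique, use the clause "$x_i\ne a$ or $x_{i'}\ne a'$" for all $i<i'$ and all equal or nonadjacent vertices $a,a'$. For CNF-SAT, split the variables into $k$ blocks, so that $N=2^{\lceil n/k\rceil}$, and take $k$ to be a large constant depending on $\eta$.

### From Block-SAT to vector sums

We use Behrend's convexity argument, in the manner of Abboud, Lewi and Williams [17]. Let $\tau(i,a)\in\mathbb Z^{3k}$ have $(1,a,a^2)$ in its $i$-th triple of coordinates and zeros elsewhere. Form $s=M+k$ sets:

- for each clause $C$, the set $\{\tau(i,a):(i,a)\in C\}$;
- for each $i\in[k]$, the set $\{-t\,\tau(i,a):a\in[N],\ 0\le t\le M\}$.

The instance is satisfiable if and only if one can select one vector from each set so that the sum is zero.

Given a solution, let each clause select a pair that satisfies it. Let variable $i$ select $-t\,\tau(i,x_i)$, where $t$ is the number of clauses that selected index $i$.

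Conversely, suppose that the sum is zero and that variable $i$ selects $-t\,\tau(i,x_i)$. Then exactly $t$ clauses select index $i$, and their values satisfy $\sum_ja_j=tx_i$ and $\sum_ja_j^2=tx_i^2$. Hence $\sum_j(a_j-x_i)^2=0$, so $x_i$ satisfies all these clauses.

Put $U=MN^2$ and replace each vector $y$ by $(U\mathbf 1+y,\ U\mathbf 1-y)\in\mathbb N^{6k}$. Call the resulting sets $S_1,\dots,S_s$. Every vector now has coordinate sum $g=6kU$, and the target is $b=sU$ in every coordinate. Every selection has the same coordinate sum as the target. It therefore suffices to find a selection whose sum is at least the target in all coordinates, or at most the target in all coordinates.

The remaining gadgets adapt those of [1, 10, 11]. Put $T=g\sum_i|S_i|$ and $\Delta=b+T$. Both graphs contain:

- *counters* $z_1,\dots,z_{6k}$;
- a *selector* for each set $S_i$, adjacent to one *root* for each vector of $S_i$;
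- for each root, with vector $y$, a set of $g$ *ports*. Each port is adjacent to one counter, and $y_j$ of them are adjacent to $z_j$.

There are $T$ ports in total.

### Bounded Degree Vertex Deletion

Join each port to its root through a new *guard* vertex, and give the guard $\Delta$ pendant leaves. Add leaves so that each selector has degree $\Delta+1$ and each counter has degree $\Delta+b$. The deletion budget is $T+s$. Removing the counters leaves a forest of height three.

Given a selection that meets the target, delete the selected roots, their ports, and the guards of all other roots. This deletes $T+s$ vertices. Each counter loses $b$ neighbors, each selector loses one, and each surviving guard keeps only its leaves. All other vertices have degree at most $\Delta$.

Conversely, consider a solution within the budget. It must meet each set consisting of a guard, its leaves and its port. It must also meet the closed neighborhood of each selector. These $T+s$ sets are disjoint, so the solution contains exactly one vertex from each and nothing else.

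In particular, at most one root is deleted per selector. If a port is deleted, then its guard and the guard's leaves survive, so its root must be deleted. Each counter survives with all its leaves, so it must lose at least $b$ ports. Select the vectors of the deleted roots, and select an arbitrary vector for each selector that has no deleted root. The sum is at least the target.

### Defective Coloring with two colors

Join each port directly to its root, and add two vertices $o_0$ and $o_1$. To *pin* a vertex $v$ to $c\in\{0,1\}$, add $2\Delta+1$ common neighbors of $v$ and $o_c$. If $v$ and $o_c$ had different colors, one of them would have $\Delta+1$ neighbors of its own color. If they have the same color, giving the new vertices the other color creates no monochromatic edge.

Give $o_1$ a set of $\Delta+1$ leaves pinned to 0. This forces $o_0$ and $o_1$ to have different colors, which we name 0 and 1. Then add the following:

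- Pin the selector of $S_i$ to 0, and give it $\Delta+1-|S_i|$ leaves pinned to 0.
- Give each root $\Delta$ leaves pinned to 1.
- Pin each counter to 0, and give it $\Delta-b$ leaves pinned to 0.

Removing the counters, $o_0$ and $o_1$ leaves a forest of height three.

In a valid coloring, each selector has a root of color 1, and all ports of that root have color 0. Each counter has at most $b$ ports of color 0. Choosing one such root per selector gives a sum that is at most the target.

Conversely, take a selection that meets the target. Color the selected roots 1 and their ports 0. Color the other roots 0 and their ports 1. The selectors, counters and selected roots have exactly $\Delta$ neighbors of their own color, and every other vertex has at most one. This proves Theorem 4. ∎

## 7. What remains open

Theorem 1 gives an exponent $o(\mathrm{tw})$ when the treewidth is asymptotically larger than $m\varepsilon(m)$. It gives no improvement for cliques, planar grids, or the long constructions of [1]. In particular, it does not decide whether $k$-Clique can be solved in time $n^{o(k)}$, or whether the pathwidth and vertex cover algorithms discussed in [1] are optimal. The gain is asymptotic and appears only for very large patterns.
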